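\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\begin{document}

\title[Mihlin's theorem on arbitrary manifolds]{A characterization of Mihlin's theorem for Schr\"odinger operators on arbitrary manifolds and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

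\begin{abstract}
Let $M$ be a connected weighted Riemannian manifold, with no assumption on curvature, volume or the heat kernel. We prove that Mihlin's multiplier theorem holds for all Schr\"odinger operators $\Delta+V$, $V\geq0$, if and only if $M$ satisfies a capacity inequality involving only first derivatives. A bound for the semigroups at real times is also equivalent. One exponent $p\neq2$ gives every $1<p<\infty$. If the inequality fails, Mihlin's theorem fails for a generic potential and every $p\neq2$. It follows that the multiplier theorem for Schr\"odinger operators is invariant under quasi-isometries, and that it holds on a connected sum exactly when it holds on each summand. We also give a complete example of doubly exponential volume growth on which it holds for every $p$, while the number of derivatives must tend to infinity as $p\to1$.
\end{abstract}

\maketitle

\section{Introduction}

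Let $H$ be a nonnegative self-adjoint operator whose semigroup is contractive on every $L^p$. By the theorems of Stein \cite{St}, Cowling \cite{Co}, and Carbonaro and Dragi\v cevi\'c \cite{CD}, $\mm(H)$ is bounded on $L^p$, $1<p<\infty$, when $\mm$ is bounded and holomorphic in a large enough sector. These results use no geometry. On noncompact symmetric spaces some holomorphy is necessary \cite{CS}. A basic problem is to decide on which spaces finitely many derivatives suffice.

For $\mm\in C^N((0,\infty))$, put $\mm(0)=0$ and
$$
A_N(\mm)=\max_{0\leq j\leq N}\sup_{\lambda>0}\lambda^j|\mm^{(j)}(\lambda)|.
$$
We say that $H$ \emph{satisfies Mihlin's theorem on $L^p$} if there are $C$ and $N$ such that
\begin{equation}\label{eq:M}
\|\mm(H)\|_{p\to p}\leq CA_N(\mm)\qquad\text{for all }\mm\in C^N((0,\infty)).
\end{equation}
Hebisch \cite{Heb} proved this for all Schr\"odinger operators with nonnegative potentials on $\mathbb R^d$. By the theorem of Duong, Ouhabaz and Sikora \cite[Theorem 3.1]{DOS}, the same is true, for all $1<p<\infty$, on every complete manifold with volume doubling and a Gaussian upper bound for the heat kernel. These two hypotheses together are stable under quasi-isometries \cite{Gr}.

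The simplest non-doubling manifolds are connected sums such as $\mathbb R^m\sharp(\mathbb R^n\times\mathbb S^{m-n})$, $m>n\geq3$. On this manifold Chen, Sikora and Yan \cite{CSY} estimated compactly supported multipliers, with a loss at low frequencies. Bui, Duong, Li and Wick \cite{BDLW} treated multipliers of Laplace transform type, and a one-dimensional model is analysed in \cite{CHSY}. Recently Chen, Li and Yan \cite{CLY} proved Mihlin's theorem for its Laplacian. Their proof uses the heat kernel estimates of \cite{GS}, the exact product form of the ends, and $n>2$. The general problem of transferring a multiplier theorem from the ends to a connected sum is raised by He \cite[Problem 9.3]{He}.

We determine all manifolds on which the theorem of Hebisch holds. A \emph{weighted manifold} is a connected smooth manifold $M$ without boundary, with a measurable Riemannian metric and a measure $\mu$ that are locally comparable to a smooth metric and its volume. It need not be complete. Put $\W=W_0^{1,2}(M)$, and let $\Delta\geq0$ be the operator of the form $\int|\nabla f|^2\,d\mu$ on $\W$. For an open set $\Omega\subset M$ and $0\leq V\in L^1_{\rm loc}(\Omega)$, let $\Delta_\Omega+V$ be the operator of the form $\int(|\nabla f|^2+V|f|^2)\,d\mu$ on $W_0^{1,2}(\Omega)\cap L^2(V\,d\mu)$. Write $\lambda(H)$ for the bottom of the $L^2$ spectrum of $H$.

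A \emph{test function} is a bounded real function in $W^{1,2}_{\rm loc}(M)$. For $0\leq u\in\W$ and $0<a<b$, put
$$
\capa_u(a,b)=\inf\int_M|\nabla\chi|^2u^2\,d\mu.
$$
The infimum is over test functions $0\leq\chi\leq1$ with $\chi=0$ on $\{u\leq a\}$ and $\chi=1$ on $\{u\geq b\}$. We call these functions admissible.

\begin{definition}\label{def:C}
The manifold $M$ satisfies \emph{condition} (C) if for every $\kappa\geq1$ there are $C,\delta>0$ with the following property. Whenever $\Lambda>0$ and $0\leq u\in\W$ satisfy the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\int_M\psi^2|\nabla u|^2\,d\mu\leq\kappa\int_M(|\nabla\psi|^2+\Lambda\psi^2)u^2\,d\mu
\end{equation}
for all test functions $\psi$, one has
\begin{equation}\label{eq:C}
\capa_u(\eps,1)\leq C\eps^\delta\Lambda\int_Mu^2\,d\mu,\qquad0<\eps\leq\tfrac12.
\end{equation}
\end{definition}

Inequality \eqref{eq:cacc} is an averaged form of $|\nabla\log u|\lesssim\sqrt\Lambda$. It resembles the cutoff Sobolev inequality of Barlow and Bass \cite{BB}. Inequality \eqref{eq:C} says that the measure $u^2\,d\mu$ has a bottleneck between distant levels of $u$.

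The number $1/\delta$ acts as a dimension. Let $r$ be the distance to a point. On $\mathbb R^d$, the function $(1+r)^{-d/2}e^{-(r-R)_+}$ has mass $\int u^2\approx\log R$, and the capacity between $r=1$ and $r=R$ is of order $R^{-2}$. Hence $\delta\leq4/d$. On hyperbolic space, $e^{-(d-1)r/2}e^{-(r-R)_+}$ has mass of order $R$ and capacity of order $1/R$, so (C) fails.

Our main result is the following.

\begin{theorem}\label{thm:main}
For every weighted manifold $M$, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item For each smooth $V\geq0$ there is $p\in(1,\infty)$, $p\neq2$, such that $\Delta+V$ satisfies Mihlin's theorem on $L^p$.
\item For each $1<p<\infty$ there are $C,N$ such that \eqref{eq:M} holds for $H=\Delta_\Omega+V$, for all open $\Omega\subset M$ and all $0\leq V\in L^1_{\rm loc}(\Omega)$.
\item There are $p\in[1,\infty]$, $p\neq2$, and $C,N$ such that
\begin{equation}\label{eq:S}
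\|e^{-tH}\|_{p\to p}\leq C\bigl(1+t\lambda(H)\bigr)^Ne^{-t\lambda(H)},\qquad t>0,
\end{equation}
for all $H=\Delta+V$ with $0\leq V\in L^\infty(M)$.
\item $M$ satisfies {\rm(C)}.
\end{enumerate}
If they fail, the potentials with the property in {\rm(i)} form a meagre subset of $C^\infty(M;[0,\infty))$.
\end{theorem}

Estimates of the type \eqref{eq:S} go back to Simon \cite{Si80}; see also \cite{Ou,Vo}. For $p=\infty$, the left side is the largest survival probability of Brownian motion killed at rate $V$.

Two weighted structures on a manifold are \emph{quasi-isometric} if their metrics and their measures are comparable with global constants. We write $M=M_1\sharp\cdots\sharp M_k$ if $M\setminus K$ is isomorphic to the disjoint union of the $M_i\setminus K_i$, where $K$ and $K_i$ are compact sets with smooth boundary.

\begin{theorem}\label{thm:stable}
The properties in Theorem \ref{thm:main} are invariant under quasi-isometries. They hold on $M_1\sharp\cdots\sharp M_k$ if and only if they hold on every $M_i$.
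\end{theorem}

This solves the gluing problem for the Schr\"odinger form of Mihlin's theorem, with no other hypothesis on the summands. Together with \cite{DOS} it gives the following.

\begin{corollary}\label{cor:ends}
Let $M_1,\dots,M_k$ be complete manifolds with volume doubling and Gaussian upper bounds. Then assertion {\rm(ii)} of Theorem \ref{thm:main} holds on every weighted manifold quasi-isometric to $M_1\sharp\cdots\sharp M_k$.
\end{corollary}

The ends may be parabolic, no Poincar\'e inequality is required, and the coefficients may be merely measurable.

Multiplier theorems are usually obtained by interpolation from a weak type $(1,1)$ or Hardy space estimate. That method gives one value of $N$ for all $p$. The next result shows that it cannot prove Theorem \ref{thm:main}.

\begin{theorem}\label{thm:example}
There is a complete weighted manifold of doubly exponential volume growth, with $\lambda(\Delta)>0$, which satisfies {\rm(C)}. On this manifold, the number $N$ in Theorem \ref{thm:main}{\rm(ii)} must satisfy $N\geq\log_2p'-4$ for $1<p<2$.
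\end{theorem}

The main step is the implication from (iv) to (ii). We move the $L^p$ bound for the resolvent away from $p=2$ in small steps, as in the theorem of \v Sne\u\i berg \cite{Sn}. In that theorem the step shrinks when the norm grows. Here (C) gives a step of fixed size. We write a matrix element of the resolvent as the flux of a Wronskian. If the two data are spread over sets of very different measures, this flux must cross a bottleneck.

Section \ref{sec:ground} reduces (C) to ground states and extends it to inequalities with an error term. Section \ref{sec:real} proves that (ii) implies (iii) and that (iii) implies (iv). Sections \ref{sec:res} and \ref{sec:mult} prove that (iv) implies (ii). Section \ref{sec:glue} treats gluing and completes the proofs of Theorems \ref{thm:main} and \ref{thm:stable}. Section \ref{sec:example} proves Theorem \ref{thm:example}.

Integrals are taken with respect to $\mu$ unless another measure is shown. Pointwise statements hold almost everywhere, and functions on $\Omega$ are extended by zero. We fix
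$$
\theta(s)=\min\{1,(s-1)_+\}.
$$

\section{Caccioppoli inequalities and ground states}\label{sec:ground}

\subsection{Preliminary estimates}

We use the chain rule for Lipschitz maps, and the fact that a gradient vanishes on each level set. We also use that $f\in W^{1,2}(\Omega)$ belongs to $W_0^{1,2}(\Omega)$ if $|f|$ is bounded by an element of $W_0^{1,2}(\Omega)$.

Multiplying the metric or the measure by a constant changes none of the constants in (C), \eqref{eq:M} or \eqref{eq:S}. This allows us to take $\Lambda=1$. Extension by zero shows that (C) passes to connected open subsets. The admissible function $\theta(2u)$ gives
\begin{equation}\label{eq:trivial}
\capa_u(\eps,1)\leq4\int|\nabla u|^2,\qquad0<\eps\leq\tfrac12.
\end{equation}
Thus only small $\eps$ matter in \eqref{eq:C}.

\begin{lemma}\label{lem:cacc}
Let $H=\Delta_\Omega+V$ and $f\in\Dom(H)$. Let $\phi\geq0$ be Lipschitz and piecewise $C^1$ on $[0,\infty)$, with $\phi(0)=0$ and $t\phi'(t)\geq\alpha\phi(t)$, where $0<\alpha\leq1$. For every test function $\psi$,
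\begin{equation}\label{eq:general}
\int\psi^2\frac{\phi(|f|)}{|f|}|\nabla f|^2
\leq\frac4{\alpha^2}\int|\nabla\psi|^2|f|\phi(|f|)+\frac2\alpha\int\psi^2|Hf|\phi(|f|).
\end{equation}
The same holds for $\phi(t)=t^{s-1}$, $1<s<\infty$, with $\alpha=\min\{1,s-1\}$. If $f,Hf\in L^s$, then $|f|^{s/2}\in\W$.
\end{lemma}

\begin{proof}
Denote the three integrals by $I,X,Y$, and assume $X<\infty$. The function $F=\overline f\phi(|f|)/|f|$ is a Lipschitz function of $f$, and $F\nabla\psi\in L^2$ because $\phi(t)\leq Ct$. Hence $\psi^2F$ is in the form domain. We have $VfF\geq0$ and
$$
\operatorname{Re}(\nabla f\cdot\nabla F)=\phi'(|f|)\bigl|\nabla|f|\bigr|^2+\frac{\phi(|f|)}{|f|}\Bigl(|\nabla f|^2-\bigl|\nabla|f|\bigr|^2\Bigr).
$$
Testing $Hf$ against $\psi^2F$ gives $\alpha I\leq2\sqrt{IX}+Y$, which implies \eqref{eq:general}. For $t^{s-1}$, apply monotone convergence to $\min\{nt,t^{s-1}\}$. Finally, take $\psi=1$. The functions $\min\{n|f|,|f|^{s/2}\}$ are then bounded in $\W$, and they converge to $|f|^{s/2}$ in $L^2$.
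\end{proof}

\subsection{Ground states}

We call $v$ a \emph{ground state with parameter $\Lambda$} if
$$
0\leq v\in\Dom(\Delta),\qquad|\Delta v|\leq\Lambda v.
$$
If $v\neq0$, then $v$ is continuous and positive, by the local theory of De Giorgi and Moser. With $W=-\Delta v/v$, we have the usual ground state identity
\begin{equation}\label{eq:gs}
\int(|\nabla f|^2+Wf^2)=\int|\nabla(f/v)|^2v^2,\qquad f\in\W\text{ real}.
\end{equation}
It follows by testing against $f^2/v$ for $f\in C_c^\infty(M)$, and by density.

We say that $M$ satisfies $(\mathrm C_0)$ if \eqref{eq:C} holds, with fixed constants $C_0,\delta_0$, for all $\Lambda>0$ and all ground states with parameter $\Lambda$. By Lemma \ref{lem:cacc}, ground states satisfy \eqref{eq:cacc} with $\kappa=4$. Thus (C) implies $(\mathrm C_0)$. For the converse we attach a ground state to an arbitrary function.

\begin{lemma}\label{lem:dec}
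Let $0\leq w\in L^2(M)$ and $K\geq1$. There is $0\leq v\in\Dom(\Delta)$ such that $(1+\Delta)v=\min\{w,Kv\}$ and
\begin{equation}\label{eq:thin}
K\int_{\{w>Kv\}}|f|^2\leq\int(|\nabla f|^2+|f|^2),\qquad f\in\W.
\end{equation}
In particular, $-v\leq\Delta v\leq Kv$ and $\|v\|_2\leq\|w\|_2$.
\end{lemma}

\begin{proof}
Assume $w\neq0$. Put $R=(1+\Delta)^{-1}$, $v_0=Rw$ and $v_{n+1}=R\min\{w,Kv_n\}$. These functions are positive. They decrease to a solution $v$, which may be zero. The sets $S_n=\{w>Kv_n\}$ increase to $\{w>Kv\}$, and
$$
R(\mathbf1_{S_n}v_n)\leq K^{-1}v_{n+1}\leq K^{-1}v_n.
$$
Schur's test gives $\|\mathbf1_{S_n}R^{1/2}\|_{2\to2}^2=\|\mathbf1_{S_n}R\mathbf1_{S_n}\|_{2\to2}\leq1/K$. This is \eqref{eq:thin} for $S_n$. Let $n\to\infty$.
\end{proof}

\subsection{The capacity inequality with an error term}

\begin{proposition}\label{prop:robust}
Assume $(\mathrm C_0)$, and let $\kappa\geq1$. There are $C>0$ and $0<\delta\leq1$, depending only on $\kappa,C_0,\delta_0$, with the following property. Let $0\leq w\in\W$, $0\leq\nu\in L^1$, $\Lambda,t,Q>0$ and $0<\eps\leq1/2$. Suppose that
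\begin{equation}\label{eq:defect}
\int\psi^2|\nabla w|^2\leq\kappa\int(|\nabla\psi|^2+\Lambda\psi^2)w^2+\int\psi^2\nu
\end{equation}
for all test functions $\psi$, and that
\begin{equation}\label{eq:sizes}
\Lambda\int w^2\leq Q,\qquad\int\nu\leq Q,\qquad\int_{\{\eps t<w<t\}}\nu\leq\eps Q.
\end{equation}
Then $\capa_w(\eps t,t)\leq C\eps^\delta Q$. In particular, $(\mathrm C_0)$ implies {\rm(C)}.
\end{proposition}

\begin{proof}
We may assume $\Lambda=t=1$. By \eqref{eq:trivial} and \eqref{eq:defect} with $\psi=1$, we may also assume that $\eps$ is small. Take $v$ from Lemma \ref{lem:dec}, with $K=K(\kappa)$ chosen below, and put $\widetilde v=v+\eps$. Testing $\Delta v\geq-v$ against $f^2/\widetilde v$ gives
\begin{equation}\label{eq:hardy}
\int f^2|\nabla\log\widetilde v|^2\leq4\int|\nabla f|^2+2\int f^2
\end{equation}
for real $f\in C_c^\infty(M)$. Fatou's lemma extends this to real $f\in\W$.

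\smallskip\noindent\emph{Comparison of $w$ and $\widetilde v$.}
Put $G^2=|\nabla w|^2+w^2|\nabla\log\widetilde v|^2$ and
$$
\Psi=\max\Bigl\{1,\ \min\Bigl\{\frac w\eps,\ \frac1w,\ \max\Bigl\{\frac w{K\widetilde v},\frac{\widetilde v}w\Bigr\}\Bigr\}\Bigr\},\qquad\psi=\Psi^\gamma,
$$
where $0<\gamma\leq1$. The function $\Psi$ is a Lipschitz function of $(w,v)$. It equals one outside $\{\eps<w<1\}$ and is at most $\eps^{-1/2}$. Hence $\psi w\in\W$, and \eqref{eq:sizes} gives $\int\psi^2\nu\leq2Q$. Set
$$
X=\int|\nabla\psi|^2w^2,\qquad Y=\int\psi^2w^2,\qquad
Z=\int\bigl(\psi^2G^2+|\nabla(\psi w)|^2+\psi^2w^2\bigr).
$$
By \eqref{eq:defect}, and by \eqref{eq:hardy} with $f=\psi w$,
$$
Z\leq C_1(X+Y+Q)<\infty,
$$
where $C_1\geq1$ depends only on $\kappa$. Since $w^2|\nabla\log\Psi|^2\leq2G^2$, we have $X\leq2\gamma^2Z$. Choose $\gamma^2=1/(4C_1)$ and $K=4C_1$. Then $Z\leq2C_1(Y+Q)$.

On $\{w\leq Kv\}$, either $\Psi=1$, or $w>\eps$ and $\Psi\leq\widetilde v/w$. In both cases $\psi w\leq v+w$. Apply \eqref{eq:thin} to $\psi w$ on the complementary set. This gives
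$$
Y\leq\frac ZK+\int(v+w)^2\leq\frac{Y+Q}2+4Q.
$$
Consequently $Y\leq9Q$, and
\begin{equation}\label{eq:comparison}
\int\Psi^{2\gamma}G^2\leq20C_1Q.
\end{equation}

\smallskip\noindent\emph{The cutoff.}
Apply $(\mathrm C_0)$ to $\eps^{-2/5}v$. We obtain $\chi_0$, admissible for $\capa_v(\eps^{3/5},\eps^{2/5})$, with
$$
\int|\nabla\chi_0|^2v^2\leq C\eps^{\delta_0/5}Q.
$$
Put $\chi_1=\theta(w/\sqrt\eps)$ and $\sigma=\eps^{\min\{1/10,\,\delta_0/20\}}$. Let $0\leq\xi\leq1$ be a $2$-Lipschitz function of $\log(w/\widetilde v)$ which equals one when $\sigma\leq w/\widetilde v\leq1/\sigma$ and vanishes unless $\sigma/2<w/\widetilde v<2/\sigma$. Define
$$
\chi=\xi\chi_0+(1-\xi)\chi_1.
$$
Where $\xi>0$, the inequality $w\geq\eps^{1/5}$ implies $v\geq\eps^{2/5}$, and $w\leq\eps^{4/5}$ implies $v\leq\eps^{3/5}$. Thus $\chi$ is admissible for $\capa_w(\eps^{4/5},\eps^{1/5})$, and hence for $\capa_w(\eps,1)$.

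It remains to estimate $\nabla\chi$ on $\{\eps^{4/5}<w<\eps^{1/5}\}$. There
$$
w|\nabla\chi|\leq\xi w|\nabla\chi_0|+CG\mathbf1_{\{\xi<1\}}.
$$
If $\xi\nabla\chi_0\neq0$, then $\widetilde v\leq2v$ and $w\leq4v/\sigma$. If $\xi<1$, then $\Psi\geq1/(K\sigma)$. By \eqref{eq:comparison},
$$
\int|\nabla\chi|^2w^2\leq C\bigl(\sigma^{-2}\eps^{\delta_0/5}+\sigma^{2\gamma}\bigr)Q\leq C\eps^\delta Q.\qedhere
$$
\end{proof}

\section{The semigroup at real times}\label{sec:real}

\begin{lemma}\label{lem:MS}
Suppose that $H=\Delta_\Omega+V$ satisfies \eqref{eq:M} for all smooth $\mm$ that vanish near zero and tend to zero at infinity. Then \eqref{eq:S} holds with the same $p$ and $N$, and with a constant depending only on $C$ and $N$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(H)$. If $t\lambda\leq2$, use contractivity. Otherwise fix a smooth $F$ with $F(x)=e^{-x}$ for $x\geq0$ and $F(x)=0$ for $x\leq-1$. For $\mm(s)=F(t(s-\lambda))$, we have $\mm(H)=e^{t\lambda}e^{-tH}$ and $A_N(\mm)\leq C(1+t\lambda)^N$.
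\end{proof}

Integration of \eqref{eq:S} against $e^{st}\,dt$ gives
\begin{equation}\label{eq:real-res}
\|(H-s)^{-1}\|_{p\to p}\leq\frac C\sigma\Bigl(1+\frac s\sigma\Bigr)^N
\quad\text{if }s\geq0,\ \sigma>0,\ \lambda(H)\geq s+\sigma.
\end{equation}
This resolvent preserves nonnegative functions.

\begin{proposition}\label{prop:SC}
Assertion {\rm(iii)} of Theorem \ref{thm:main} implies {\rm(C)}. The constants depend only on $\kappa$ and on $p,C,N$.
\end{proposition}

\begin{proof}
By duality and interpolation with $L^2$, we may assume $1<p<2$. By Proposition \ref{prop:robust}, it suffices to prove \eqref{eq:C} for a ground state $v\neq0$ with parameter one. Put
$$
Q=\int v^2,\qquad E=\{v>\tfrac14\},\qquad L=\Delta-\frac{\Delta v}v+\mathbf1_E.
$$
By \eqref{eq:gs}, $L\geq0$. Also $L+1=\Delta+V$ with $0\leq V\leq3$. For $0<\sigma<1$, estimate \eqref{eq:real-res} gives $\|(L+\sigma)^{-1}\|_{p\to p}\leq C\sigma^{-N-1}$.

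Let $F=(L+\sigma)^{-1}(\mathbf1_Ev)$ and $\psi=F/v$. Since $Lv=\mathbf1_Ev$, we have $(L+\sigma)(v-F)=\sigma v$. Hence $0\leq\psi\leq1$. Test the last equation against $v-F$ and use \eqref{eq:gs}:
\begin{equation}\label{eq:soft1}
\int|\nabla\psi|^2v^2+\int_E(1-\psi)^2v^2\leq\sigma Q.
\end{equation}
The $L^p$ bound gives
\begin{equation}\label{eq:soft2}
\int\psi^2v^p\leq\int F^p\leq C\sigma^{-2N-2}\int_Ev^p\leq C\sigma^{-2N-2}Q.
\end{equation}
Apply Lemma \ref{lem:cacc} to $v$ twice. First use $\phi(t)=(t-1/4)_+$ and the test function $1-\psi$. Then use $\phi(t)=\min\{t,(2\eps)^{2-p}t^{p-1}\}$ and the test function $\psi$. By \eqref{eq:soft1} and \eqref{eq:soft2},
$$
\int_{\{v>1/2\}}(1-\psi)^2|\nabla v|^2+\int_{\{v<2\eps\}}\psi^2|\nabla v|^2
\leq C\bigl(\sigma+\eps^{2-p}\sigma^{-2N-2}\bigr)Q.
$$
The function $\chi=(1-\psi)\theta(2v)+\psi\,\theta(v/\eps)$ is admissible for $\capa_v(\eps,1)$, and
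$$
v|\nabla\chi|\leq v|\nabla\psi|+2(1-\psi)|\nabla v|\mathbf1_{\{v>1/2\}}+2\psi|\nabla v|\mathbf1_{\{v<2\eps\}}.
$$
The choice $\sigma=\eps^{(2-p)/(2N+3)}$ gives $\capa_v(\eps,1)\leq C\sigma Q$.
\end{proof}

\section{Resolvent estimates}\label{sec:res}

In this section and the next, $M$ satisfies (C) and $H=\Delta_\Omega+V$. No constant depends on $\Omega$ or $V$.

\begin{lemma}\label{lem:step}
Let $1<p_0<2$. There are $C$ and $0<\eta<1/p_0'$ with the following property. Let $p_0\leq p\leq2$, $|z|=1$, $z\notin\mathbb R$, and $T=(H-z)^{-1}$. Suppose $\|T\|_{p\to p}\leq B$, where $B\geq1$. If $E_1,E_2\subset\Omega$ have finite positive measures $a_1,a_2$, and
$$
|g|\leq a_1^{-1/p}\mathbf1_{E_1},\qquad|h|\leq a_2^{-1/p'}\mathbf1_{E_2},
$$
then
\begin{equation}\label{eq:step}
\Bigl|\int(Tg)h\Bigr|\leq CB^{p'}(a_1/a_2)^\eta.
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=a_1/a_2$ and $\eps=\tau^{1/(3p')}$. If $\eps>1/2$, the $L^p$ bound suffices. Assume $\eps\leq1/2$.

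The operator $T$ is symmetric for the bilinear pairing, so $\|T\|_{p'\to p'}\leq B$. Put
$$
f=Tg,\qquad k=Th,\qquad u=|f|^{p/2}+|k|^{p'/2},\qquad I=\int fh=\int gk.
$$
Then $|f|\leq u^{2/p}$, $|k|\leq u^{2/p'}$ and $\int u^2\leq4B^{p'}$. Apply Lemma \ref{lem:cacc} to $f$ with $s=p$ and to $k$ with $s=p'$, using $|Hf|\leq|f|+|g|$ and $|Hk|\leq|k|+|h|$. It shows that $u\in\W$ satisfies \eqref{eq:defect} with $\Lambda=1$, $\kappa=\kappa(p_0)$, and
$$
\nu=\kappa\bigl(|g|u^{2/p'}+|h|u^{2/p}\bigr).
$$
Choose $t>0$ with $a_1t^2=\tau^{1/3}$. Since $p'\geq2$, we have $a_2(\eps t)^2\geq\tau^{-1/3}$. Therefore
\begin{equation}\label{eq:sources}
\begin{aligned}
\int_{\{u<t\}}|g|u^{2/p'}&\leq(a_1t^2)^{1/p'}=\eps,\\
\int_{\{u>\eps t\}}|h|u^{2/p}&\leq(a_2\eps^2t^2)^{-1/p'}\int u^2\leq\eps\int u^2.
\end{aligned}
\end{equation}
With H\"older's inequality, this proves \eqref{eq:sizes} for $Q=CB^{p'}$. Proposition \ref{prop:robust} provides $\chi$, admissible for $\capa_u(\eps t,t)$, such that
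\begin{equation}\label{eq:cut}
\int|\nabla\chi|^2u^2\leq C\eps^\delta Q.
\end{equation}

\smallskip\noindent\emph{The flux identity.}
The gradient of $\chi$ vanishes outside $\Sigma=\{\eps t<u<t\}$, and $f,k$ are bounded on $\Sigma$. Hence $\chi f$ and $\chi k$ are in the form domain. Test $(H-z)f=g$ against $\chi k$ and $(H-z)k=h$ against $\chi f$, and subtract. The terms containing $V-z$ cancel, and we obtain
\begin{equation}\label{eq:flux}
I=\int(1-\chi)gk+\int\chi fh+\int_\Sigma\nabla\chi\cdot(k\nabla f-f\nabla k).
\end{equation}
By \eqref{eq:sources}, the first two terms are at most $C\eps Q$ in modulus.

\smallskip\noindent\emph{The energy of the Wronskian.}
Put $\beta=2/p-1\in[0,1)$. Where $f\neq0$, we have $|k|/u\leq u^{-\beta}\leq|f|^{p/2-1}$. Lemma \ref{lem:cacc} with $\psi=1$ gives
$$
\int_\Sigma u^{-2}|k\nabla f|^2\leq\int|f|^{p-2}|\nabla f|^2\leq CQ.
$$
For the other term take $\psi=\min\{u,t\}^\beta\min\{1,u/(\eps t)\}$. Then $\psi\leq u^\beta$ and $|\nabla\psi|\leq2u^{\beta-1}|\nabla u|$. On $\Sigma$ we have $|f|/u\leq\psi$. Apply Lemma \ref{lem:cacc} to $k$ with $s=2$. Since $u^\beta|k|\leq u$ and $u^{2\beta}|k|\leq u^{2/p}$, it gives
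$$
\int_\Sigma u^{-2}|f\nabla k|^2\leq\int\psi^2|\nabla k|^2\leq C\int(|\nabla u|^2+u^2+\nu)\leq CQ.
$$
By Cauchy--Schwarz and \eqref{eq:cut}, the last term of \eqref{eq:flux} is at most $C\eps^{\delta/2}Q$. This proves \eqref{eq:step} with $\eta=\delta/(6p_0')$.
\end{proof}

\begin{proposition}\label{prop:res}
For every $1<p<\infty$ there are $C$ and an integer $N\geq1$ such that
\begin{equation}\label{eq:res}
\|(H-z)^{-1}\|_{p\to p}\leq\frac C{|z|}\Bigl(\frac{|z|}{|\operatorname{Im}z|}\Bigr)^N,\qquad z\in\mathbb C\setminus\mathbb R.
\end{equation}
\end{proposition}

\begin{proof}
By scaling and duality, it suffices to treat $|z|=1$ and an exponent $p_0<2$. Estimate \eqref{eq:step} says that $T$ is of restricted weak type $(q,q)$, where $1/q=1/p+\eta<1$. Interpolate with the $L^p$ bound, using the Marcinkiewicz theorem in the form of \cite[Chapter V, Theorem 3.15]{SW}. We obtain
$$
\|T\|_{p\to p}\leq B\quad\Longrightarrow\quad\|T\|_{r\to r}\leq CB^{p_0'},\qquad\frac1r=\frac1p+\frac\eta2.
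$$
Start from $p=2$ and $B=1/|\operatorname{Im}z|$. Since $\eta$ depends neither on $B$ nor on $p\in[p_0,2]$, a fixed number of steps reaches an exponent $r\leq p_0$. Interpolation between $L^r$ and $L^2$ completes the proof.
\end{proof}

\section{Spectral multipliers}\label{sec:mult}

Estimate \eqref{eq:res} controls one dyadic frequency at a time. For Fourier multipliers, Carbery \cite{Ca} and Seeger \cite{Se} summed such estimates by Calder\'on--Zygmund theory, which is not available here. We use energy estimates instead. The splitting into a diagonal and a weighted term follows the Burkholder--Rosenthal inequality for martingales \cite{Bu}.

\subsection{A square function estimate}

\begin{lemma}\label{lem:square}
Let $4\leq p<\infty$ and let $N$ be as in \eqref{eq:res}. If $1/4\leq|z|\leq4$ and $y=|\operatorname{Im}z|>0$, then, for every finite family $g_j\in L^2\cap L^p$,
$$
\Bigl\|\Bigl(\sum_j|(2^{-j}H-z)^{-1}g_j|^2\Bigr)^{1/2}\Bigr\|_p
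\leq Cy^{-N-1}\Bigl\|\Bigl(\sum_j|g_j|^2\Bigr)^{1/2}\Bigr\|_p.
$$
\end{lemma}

\begin{proof}
Let $\sigma=cy\leq1/2$, where $c>0$ is small. Split the indices into $O(\log(1/\sigma))$ residue classes. It is then enough to prove the bound $Cy^{-N}$ for solutions of
\begin{equation}\label{eq:system}
Hf_j=\lambda_j(zf_j+g_j),\qquad1\leq j\leq n,\qquad0<\lambda_{j-1}\leq\sigma^2\lambda_j.
\end{equation}
Put $q=p/2\geq2$, $S_j=\sum_{i\leq j}|f_i|^2$, $G_j=\sum_{i\leq j}|\nabla f_i|^2$, $S=S_n$ and $\Gamma=\sum_j|g_j|^2$. Set
$$
X=\int S^q,\qquad Y=\int\Gamma^{1/2}S^{q-1/2},\qquad D_j=\frac1{\lambda_j}\int G_jS_j^{q-1}.
$$
By \eqref{eq:res}, $X$ and $Y$ are finite.

Test the $i$th equation against $\overline{f_i}\min\{S_j,R\}^{q-1}$, sum over $i\leq j$, and take real parts. The term with $V$ is nonnegative. So is the term with the gradient of the weight, because $2\operatorname{Re}\sum_{i\leq j}\overline{f_i}\nabla f_i=\nabla S_j$. Letting $R\to\infty$ and summing in $j$, we get
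\begin{equation}\label{eq:D}
\sum_jD_j\leq\sum_j\sum_{i\leq j}\frac{\lambda_i}{\lambda_j}\int(4|f_i|^2+|f_ig_i|)S^{q-1}\leq8X+2Y.
\end{equation}

For $j\geq2$, test the $j$th equation against $\overline{f_j}S_{j-1}^{q-1}(1-\theta(S_j/R))$ and take imaginary parts. The term with the gradient of the last factor is at most $C\int_{\{S_j>R\}}G_jS_j^{q-1}$, which tends to zero by \eqref{eq:D}. Since $|\nabla S_{j-1}|\leq2(S_{j-1}G_{j-1})^{1/2}$ and $q\geq2$,
$$
|f_j|\,|\nabla f_j|\,|\nabla S_{j-1}^{q-1}|\leq C(G_jS_j^{q-1})^{1/2}(G_{j-1}S_{j-1}^{q-1})^{1/2}.
$$
We therefore obtain
$$
y\int|f_j|^2S_{j-1}^{q-1}\leq\int|f_jg_j|S^{q-1}+C\sigma(D_jD_{j-1})^{1/2}.
$$
Now sum the inequalities $S_j^q-S_{j-1}^q\leq C(|f_j|^p+|f_j|^2S_{j-1}^{q-1})$. By \eqref{eq:res} and \eqref{eq:D},
$$
X\leq Cy^{-Np}\int\Gamma^q+Cy^{-1}Y+Cc\,X.
$$
Choose $c$ so that the last term is absorbed. Since $Y\leq X^{1/p'}\|\Gamma^{1/2}\|_p$, we conclude that $X^{1/p}\leq Cy^{-N}\|\Gamma^{1/2}\|_p$.
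\end{proof}

\subsection{The multiplier theorem}

The passage from square function estimates to multipliers is standard; compare \cite{KW}.

\begin{proposition}\label{prop:CM}
Condition {\rm(C)} implies assertion {\rm(ii)} of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
By interpolation and duality, we may assume $p\geq4$. Put $\varphi(\lambda)=e^{-\lambda}-e^{-2\lambda}$. Every finite sum $\sum_j\pm\varphi(2^{-j}\lambda)$ has the form $\lambda\int_0^\infty e^{-t\lambda}a(t)\,dt$ with $|a|\leq1$. Such multipliers of the generator of a symmetric contraction semigroup are bounded on $L^r$, $1<r<\infty$, with a bound depending only on $r$ \cite{St,Co}. Khinchin's inequality gives
\begin{equation}\label{eq:LP}
\Bigl\|\Bigl(\sum_j|\varphi(2^{-j}H)f|^2\Bigr)^{1/2}\Bigr\|_r\leq C_r\|f\|_r.
\end{equation}

Choose $\zeta\in C_c^\infty((1/2,2))$ with $\sum_j\zeta(2^{-j}\lambda)=1$ for $\lambda>0$, and put $F_j(\lambda)=\mm(2^j\lambda)\zeta(\lambda)/\varphi(\lambda)^2$. Fix $\tau\in C_c^\infty((-1,1))$ equal to one near zero, and set
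$$
\widetilde F_j(x+iy)=\tau(y)\sum_{k=0}^{N+1}F_j^{(k)}(x)\frac{(iy)^k}{k!}.
$$
Then $|\overline\partial\widetilde F_j|\leq CA_{N+2}(\mm)|y|^{N+1}$. The Helffer--Sj\"ostrand formula \cite{Da} reads
$$
F_j(2^{-j}H)=\frac1\pi\int_{\mathbb C}\overline\partial\widetilde F_j(z)\,(2^{-j}H-z)^{-1}\,dx\,dy.
$$
By Lemma \ref{lem:square} and Minkowski's inequality, the map $(g_j)\mapsto(F_j(2^{-j}H)g_j)$ has norm at most $CA_{N+2}(\mm)$ on $L^p(\ell^2)$. For $f\in L^2\cap L^p$ and $h\in L^2\cap L^{p'}$, the spectral theorem gives
$$
\langle\mm(H)f,h\rangle=\sum_j\bigl\langle F_j(2^{-j}H)\varphi(2^{-j}H)f,\ \varphi(2^{-j}H)h\bigr\rangle.
$$
Apply H\"older's inequality, and \eqref{eq:LP} with $r=p$ and $r=p'$. This proves \eqref{eq:M} with $N+2$ derivatives.
\end{proof}

\section{Gluing and the proofs of the main theorems}\label{sec:glue}

\subsection{A gluing lemma}

Let $(U_i)$ be a locally finite cover of $M$ by connected open sets, with bounded overlap. Let $\varphi_i,\zeta_i:M\to[0,1]$ be smooth functions with compactly supported gradients, such that
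$$
\sum_i\varphi_i=1,\qquad\zeta_i=1\text{ on }\supp\varphi_i,\qquad\supp\zeta_i\subset U_i.
$$
Put $\omega=\sum_i(|\nabla\varphi_i|^2+|\nabla\zeta_i|^2)$.

\begin{lemma}\label{lem:glue}
Suppose that the $U_i$ satisfy $(\mathrm C_0)$ with common constants. Suppose also that there are $c,\eps_0>0$ such that, for all $0\leq u\in\W$ and $0<\eps<\eps_0$, one can find $\eps\leq a<b\leq1$ with
\begin{equation}\label{eq:gap}
a\leq\eps^cb,\qquad\int_{\{a<u<b\}}\omega u^2\leq\eps^c\int|\nabla u|^2.
\end{equation}
Then $M$ satisfies {\rm(C)}.
\end{lemma}

\begin{proof}
Let $u$ satisfy \eqref{eq:cacc}, so that $\int|\nabla u|^2\leq\kappa\Lambda\int u^2$. Take $\eps<\eps_0$ so small that $\sigma=\eps^{c/3}\leq1/4$, and put $\Sigma=\{a<u<b\}$. Choose a Lipschitz function $0\leq\vartheta\leq1$ which vanishes outside $(a,b)$, equals one on $[2a,b/2]$, and satisfies $|s\vartheta'(s)|^2\leq C\vartheta(s)$. The square of a piecewise linear function will do. Set
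$$
\xi_i=\zeta_i\vartheta(u),\qquad w_i=\xi_iu\in W_0^{1,2}(U_i).
$$
Apply \eqref{eq:cacc} to $\psi\xi_i$. It shows that $w_i$ satisfies \eqref{eq:defect} on $U_i$, with $4\kappa$ in place of $\kappa$ and with
$$
\nu_i=(4\kappa+2)|\nabla\xi_i|^2u^2\leq C\omega u^2\mathbf1_\Sigma+C\zeta_i^2|u\vartheta'(u)|^2|\nabla u|^2.
$$
If $\sigma^2b<w_i<\sigma b$, then $u>2a$. If in addition $\vartheta'(u)\neq0$, then $u\geq b/2$, and so
$$
\zeta_i^2|u\vartheta'(u)|^2\leq C\xi_i=Cw_i/u\leq2C\sigma.
$$
Thus \eqref{eq:sizes} holds with $\sigma$ in place of $\eps$, with $t=\sigma b$, and with
$$
Q_i=C\int_{U_i}\bigl(\Lambda u^2+|\nabla u|^2+\sigma^{-1}\omega u^2\mathbf1_\Sigma\bigr),\qquad\sum_iQ_i\leq C\Lambda\int u^2.
$$
Proposition \ref{prop:robust} gives $\chi_i$ on $U_i$, admissible for $\capa_{w_i}(\sigma^2b,\sigma b)$, with $\int|\nabla\chi_i|^2w_i^2\leq C\sigma^\delta Q_i$. Define
$$
\chi=1-\bigl(1-\theta(4u/b)\bigr)\sum_i\varphi_i(1-\chi_i).
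$$
We have $w_i\leq u$, with equality on $\supp\varphi_i\cap\{2a\leq u\leq b/2\}$. Hence $\chi=0$ on $\{u\leq\sigma^2b\}$ and $\chi=1$ on $\{u\geq\sigma b\}$. In between, $\chi=\sum_i\varphi_i\chi_i$. Therefore
$$
\capa_u(\eps,1)\leq C\sum_i\int|\nabla\chi_i|^2w_i^2+C\int_\Sigma\omega u^2\leq C\sigma^\delta\Lambda\int u^2.\qedhere
$$
\end{proof}

\subsection{Removal of a compact set}

Vogt \cite[Theorem 1.1]{Vo} proved \eqref{eq:S} with $p=\infty$, $N=d/4$ and $C=C(d)$ for all $\Delta_\Omega+V$, where $\Omega\subset\mathbb R^d$ is open and $V\geq0$. By Proposition \ref{prop:SC}, Euclidean domains satisfy (C), with constants depending only on $\kappa$ and $d$.

Condition (C) is invariant under quasi-isometries. Indeed, they preserve $\W$ and change every integral in Definition \ref{def:C} by a bounded factor, and $\kappa$ is arbitrary. In particular, small coordinate balls in $M$ satisfy (C).

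\begin{proposition}\label{prop:infinity}
Let $K\subset M$ be compact, and suppose that $M\setminus K$ has finitely many components. Then $M$ satisfies {\rm(C)} if and only if each of these components does.
\end{proposition}

\begin{proof}
Only the sufficiency needs proof. Cover $M$ by these components and finitely many small coordinate balls. The functions $\varphi_i,\zeta_i$ can be chosen locally constant outside a compact set. Then $\omega$ is bounded and supported in a connected, relatively compact, smooth domain $D$. We verify \eqref{eq:gap}.

Put $E=\|\nabla u\|_2$, and let $u_D$ be the mean of $u$ on $D$. The Sobolev--Poincar\'e inequality gives $\|u-u_D\|_{L^q(D)}\leq CE$ for some $q>2$. Let $\sigma=\eps^{1/9}\leq1/2$. One of the intervals $(\sigma^{3j+3},\sigma^{3j})$, $j=0,1,2$, contains neither $u_D$ nor $E$. For this $j$, put $a=\sigma^{3j+2}$, $b=\sigma^{3j+1}$ and $\Sigma=D\cap\{a<u<b\}$. Then $u\leq2|u-u_D|$ on $\Sigma$.

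If $E\geq b/\sigma$, then $\int_\Sigma u^2\leq\mu(D)\sigma^2E^2$. Otherwise $E\leq\sigma a$, and
$$
\int_\Sigma u^2\leq2^qa^{2-q}\int_D|u-u_D|^q\leq C\sigma^{q-2}E^2.
$$
This proves \eqref{eq:gap} for small $c$ and $\eps_0$.
\end{proof}

\subsection{The characterization and its stability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:MS} and Propositions \ref{prop:SC} and \ref{prop:CM} show that (ii), (iii) and (iv) are equivalent. Clearly (ii) implies (i). The set $\mathcal V=C^\infty(M;[0,\infty))$ is completely metrizable in the topology of local convergence of all derivatives. By Baire's theorem, it remains to prove (C) when the potentials with the property in (i) form a nonmeagre set.

Let $\mathcal F_n$ be the set of $V\in\mathcal V$ such that $H=\Delta+V$ satisfies
\begin{equation}\label{eq:Fn}
\|\mm(H)\|_{p\to p}\leq nA_n(\mm),\qquad p=2+1/n,
\end{equation}
for all $\mm$ as in Lemma \ref{lem:MS}. By Fatou's lemma, \eqref{eq:Fn} is preserved under strong resolvent convergence. Locally uniform convergence in $\mathcal V$ implies such convergence. Indeed, the forms satisfy the lower limit inequality under weak convergence, and they converge on compactly supported functions, which are a form core. Thus $\mathcal F_n$ is closed.

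By duality and interpolation, every potential with the property in (i) lies in some $\mathcal F_n$. Hence some $\mathcal F_n$ has an interior point $V_0$. There is then a compact set $K_0$ such that $\mathcal F_n$ contains every $V\in\mathcal V$ equal to $V_0$ near $K_0$.

Choose a smooth proper function $\rho\geq0$ on $M$, with regular values $\max_{K_0}\rho<a<b$, and put $U=\{\rho>b\}$. Let $P\in\mathcal V$ be positive exactly on $\{a<\rho<b\}$. Given $V\in\mathcal V$, change it inside $\{\rho<a\}$ so that it equals $V_0$ near $K_0$. Then $V+jP\in\mathcal F_n$ for all $j\geq1$. As $j\to\infty$, the forms increase to the form of $\Delta_{\{\rho<a\}\cup U}+V$. By the monotone convergence theorem for forms \cite{Si78}, \eqref{eq:Fn} holds for $\Delta_U+V$.

Bounded approximation almost everywhere extends this to all $0\leq V\in L^\infty(U)$. By Lemma \ref{lem:MS} and Proposition \ref{prop:SC}, each component of $U$ satisfies (C). There are finitely many components, since $\partial U$ is compact and smooth. Proposition \ref{prop:infinity} gives (C) on $M$.
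\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable} and Corollary \ref{cor:ends}]
The invariance of (C) was noted before Proposition \ref{prop:infinity}. For connected sums, apply that proposition to $(M,K)$ and to each $(M_i,K_i)$. In the corollary, the kernel of $e^{-t(\Delta+V)}$ on $M_i$ is dominated by the heat kernel. Hence $M_i$ satisfies (i) by \cite[Theorem 3.1]{DOS}.
\end{proof}

\section{An example with doubly exponential growth}\label{sec:example}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $Y=\{0\}\cup\{2^i:i\geq4\}$ and $q(y)=e^{-2\dist(|y|,Y)}$. Give $M=\mathbb R$ the metric $q\,dy^2$ and the measure $qe^{|y|}\,dy$. Then
$$
\int|\nabla u|^2\,d\mu=\int_{\mathbb R}|u'|^2e^{|y|}\,dy.
$$
Each interval $[2^i,2^{i+1}]$, $i\geq4$, has length between one and two, and $\mu([0,2^i])\approx e^{2^i}$. Thus $M$ is complete and has doubly exponential growth. Cauchy--Schwarz and integration by parts on each half-line give
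\begin{equation}\label{eq:line}
|u(y)|^2\leq e^{-|y|}\int|\nabla u|^2,\qquad\int_{\mathbb R}|u|^2e^{|y|}\,dy\leq4\int|\nabla u|^2
\end{equation}
for $u\in\W$. Since $q\leq1$, we have $\lambda(\Delta)\geq1/4$.

\smallskip\noindent\emph{Condition} (C).
Put $Z=\{0\}\cup\{2^i,\ 3\cdot2^i:i\geq3\}$. Cover $M$ by the components of $\{y:|y|\notin Z\}$ and by the intervals $(z-3,z+3)$ with $|z|\in Z$.

On a component, $q$ is a multiple of $e^{\pm2|y|}$. In the arc length coordinate $s=\sqrt q$, the measure is a multiple of $ds$ or of $s^2\,ds$. Thus the component is a Euclidean interval or the radial part of a spherical shell in $\mathbb R^3$. For radial potentials the first eigenfunction on a shell is radial. Hence Vogt's estimate and Proposition \ref{prop:SC} give $(\mathrm C_0)$ with common constants. After rescaling the metric and the measure, the intervals $(z-3,z+3)$ are uniformly quasi-isometric to a Euclidean interval. They too satisfy $(\mathrm C_0)$ with common constants. The cutoffs can be chosen so that
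$$
\omega\,d\mu\leq Ce^{|y|}\mathbf1_{\{\dist(|y|,Z)\leq3\}}\,dy.
$$

Every interval of length $L$ contains an open interval of length $L/12$ disjoint from $Z$. Indeed, either its left half lies in $(-\infty,0]$, or its last quarter lies in an interval $[s,2s]$, which has at most two points of $Z$ in its interior.

Let $E=\int|\nabla u|^2>0$, $L=2\log(1/\eps)$ and $\ell=L/30$. For small $\eps$, the interval $[\log E,\log E+L]$ contains an interval $[s,s+2\ell]$ at distance more than three from $Z$. Put $b^2=Ee^{-s-\ell}$ and $a^2=Ee^{-s-2\ell}$. Then $\eps\leq a<b\leq1$ and $a/b=e^{-\ell/2}$. If $u(y)>a$, then $|y|\leq s+2\ell$ by \eqref{eq:line}. If also $\omega(y)\neq0$, then $|y|\leq s$. Hence
$$
\int_{\{a<u<b\}}\omega u^2\leq Cb^2e^s=Ce^{-\ell}E.
$$
Lemma \ref{lem:glue} proves (C).

\smallskip\noindent\emph{The number of derivatives.}
Suppose that (ii) holds for some $1<p<2$ with $N$ derivatives. By Lemma \ref{lem:MS}, so does \eqref{eq:real-res}. Fix $k\geq1$, and let $L$ be a large power of two. Constants below do not depend on $L$. Choose a smooth concave $\Theta$ equal to $\min\{x,1\}$ outside $[1/2,2]$. For $0\leq j\leq k$, put
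$$
y_j=2^jL,\qquad h_j(y)=\Theta(e^{y_j-|y|}),\qquad P_j=\frac{\Delta h_j}{h_j},\qquad P=\sum_jP_j.
$$
For $y>0$ we have $\Delta u=-q^{-1}e^{-y}(e^yu')'$. Thus $P_j$ is supported in $I_j=\{\,||y|-y_j|\leq1\}$, where $q\approx1$, and $0\leq P_j\leq\Lambda$ for an absolute constant $\Lambda$. Also $\mu(I_j)\approx e^{y_j}$.

Let $\sigma=e^{-L/4}$ and $\phi=\sum_je^{-y_j/2}h_j$. On $I_j$, each term with index $i\neq j$ is at most $C\sigma^2e^{-y_j/2}$. Therefore
$$
(\Delta-P)\phi=-\sum_jP_j\sum_{i\neq j}e^{-y_i/2}h_i\geq-C\sigma^2\phi.
$$
By \eqref{eq:gs}, $\Delta-P\geq-C\sigma^2$. Put $\tau=\sigma/10$ and
$$
T=\Delta-(1-\tau)P=(1-\tau)(\Delta-P)+\tau\Delta.
$$
For large $L$ we have $T\geq\tau/8$. Since $T+\Lambda$ has a bounded nonnegative potential, \eqref{eq:real-res} gives $\|T^{-1}\|_{p\to p}\leq C\sigma^{-N-1}$.

Now let $c_j=\sigma^{-j}e^{-y_j}$ and $v=\sum_jc_jh_j$. Then
$$
Tv=\sum_jP_j\Bigl(\tau c_jh_j-(1-\tau)\sum_{i\neq j}c_ih_i\Bigr).
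$$
For $j\geq1$, we have $c_{j-1}h_{j-1}\geq\sigma c_j/e$ on $I_j$, so the $j$th term is nonpositive. Hence $0\leq v\leq\Lambda\tau c_0T^{-1}\mathbf1_{I_0}$. Taking $L^p$ norms, and keeping only $I_k$ on the left, gives
$$
\sigma^{-k}e^{-2^kL/p'}\leq C\sigma^{-N}.
$$
Let $L\to\infty$. We obtain $N\geq k-2^{k+2}/p'$. If $p'\geq8$, choose $k$ with $2^{k+2}\leq p'<2^{k+3}$. Then $N\geq k-1\geq\log_2p'-4$. For $p'<8$ there is nothing to prove.
\end{proof}

\section{Further discussions}

\begin{remark}
The iteration in Proposition \ref{prop:res} does not give a sharp value of $N$. For the Laplacian on $\mathbb R^m\sharp(\mathbb R^n\times\mathbb S^{m-n})$, the explicit order and the Hardy space estimate of \cite{CLY} are not contained in Corollary \ref{cor:ends}.
\end{remark}

\begin{remark}
The proof that (C) is necessary uses potentials. The Laplacian alone satisfies Mihlin's theorem on some solvable groups of exponential growth \cite{HS}. Theorem \ref{thm:main} does not characterize the multiplier theorem for that single operator.
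\end{remark}

\begin{remark}
If \eqref{eq:S} holds for $p=\infty$, it holds for all $p$ with the same $N$. By Section \ref{sec:example}, this endpoint estimate is strictly stronger than (C). We do not know whether it is invariant under quasi-isometries, or whether it implies a weak type $(1,1)$ multiplier theorem.
\end{remark}

\end{document}
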